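\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}
\title{On the eventual regularity of generalized quasi-geostrophic equations with arbitrarily weak dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the generalized quasi-geostrophic equation
\[
\partial_t\theta+u\cdot\nabla\theta+\nu\Lambda^\beta\theta=0,\quad u=\Lambda^\alpha\mathcal R^\perp\theta,\quad x\in\R^2 .
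\]
We first prove a general criterion for smoothing in terms of high-frequency energies. From it we deduce that, for all $\alpha\in[0,1[$ and $\beta\in]0,2[$, every Leray--Hopf solution and every vanishing viscosity limit is smooth after an explicit time. For $\alpha>0$ this was known only when $\beta>\alpha$. The conclusion persists for a dissipation $m(\Lambda)$ with $\int^\infty\frac{\mathrm dr}{r\,m(r)}<\infty$. We then construct singular and non-unique Leray--Hopf solutions, in the $L^2$ class for $\alpha>\frac12$ and in the Hamiltonian class for all $\alpha$. In these cases the integral condition is also necessary, and for small $\beta$ the waiting time is optimal up to a constant.
\end{abstract}

\section{Introduction}

The subject of this paper is the two-dimensional generalized quasi-geostrophic equation
\begin{equation}\label{gQG}
\begin{cases}
\partial_t\theta+u\cdot\nabla\theta+m(\Lambda)\theta=0,\\
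u=\Lambda^\alpha\mathcal R^\perp\theta=\nabla^\perp\Lambda^{\alpha-1}\theta,\quad \theta(0,x)=\theta_0(x),
\end{cases}
\end{equation}
where $\Lambda=\sqrt{-\Delta}$ and $\alpha\in[0,1[$. The sign convention for the Riesz transforms is immaterial, since it is reversed by $\theta\mapsto-\theta$. Throughout, the symbol $m$ is continuous and nondecreasing on $[0,\infty[$, positive on $]0,\infty[$, and of at most polynomial growth. The main example is $m(r)=\nu r^\beta$ with $\nu>0$. In that case the equation is invariant under
\begin{equation}\label{scal}
\theta(t,x)\mapsto\lambda^{\beta-\alpha-1}\theta(\lambda^\beta t,\lambda x),\quad\lambda>0,
\end{equation}
and it is called subcritical, critical or supercritical according as $\beta$ is larger than, equal to or smaller than $\alpha+1$.

Let us begin with the classical case $\alpha=0$. Global weak solutions were constructed by Resnick \cite{Res} for data in $L^2$ and by Marchand \cite{Mar} for data in $\dot H^{-1/2}$. Global regularity in the critical case is due to Kiselev, Nazarov and Volberg \cite{KNV} and to Caffarelli and Vasseur \cite{CV}. In the supercritical case, Silvestre \cite{Sil} showed that weak solutions become smooth after a finite time if $\beta$ is close to $1$. Dabkowski \cite{Dab} and Kiselev \cite{Kis} reached all $\beta>0$, and Coti Zelati and Vicol \cite{CZV} gave another proof with an explicit time. These arguments rest on the maximum principle and are run on viscous approximations.

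For $\alpha\in]0,1[$ the velocity is more singular than $\theta$. Miao and Xue \cite{MX} proved global regularity in the subcritical case; for the critical case see \cite{MX2}. The main theorem of \cite{MX} concerns $\beta\in]2\alpha,\alpha+1]$ and $\theta_0\in H^\sigma$, $\sigma>2$. It states that the vanishing viscosity limit is smooth before some time $T_1$ and after some time $T_2$. It is also observed there that the eventual estimates for the viscous approximations only need $\beta>\alpha$. Lazar and Xue \cite{LX} then proved eventual regularity for data in $L^1\cap L^2$ when, in our notation, $\alpha<\beta\le1$. The modulus of continuity method used in these works absorbs the singular part of the velocity into the dissipation, and this requires the dissipation to have the higher order. We know of no eventual regularity result for $0<\beta\le\alpha$.

Here we remove the restriction on $\beta$ and then determine how weak the dissipation can be. The inviscid equation has two quadratic invariants, the $L^2$ norm and the Hamiltonian, and we treat them together. Fix
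\[
\kappa\in\Big\{0,\frac{\alpha-1}2\Big\},\qquad D:=2+\alpha-\kappa,\qquad \|\theta\|_{\dot H^\kappa}:=\|\Lambda^\kappa\theta\|_{L^2}.
\]
The case $\kappa=0$ is the setting of \cite{MX}. The case $\kappa=\frac{\alpha-1}2$ is that of Marchand.

\begin{definition}\label{def}
Let $f_0=\Lambda^\kappa\theta_0\in L^2(\R^2)$. A real-valued $\theta$ is a \emph{weak solution} if $f=\Lambda^\kappa\theta$ is weakly continuous from $[0,\infty[$ to $L^2$, $f(0)=f_0$, and \eqref{gQG} holds in the usual commutator form \eqref{feq}. It is a \emph{Leray--Hopf solution} if moreover
\begin{equation}\label{EI}
\|f(t)\|_{L^2}^2+2\int_s^t\|m(\Lambda)^{1/2}f\|_{L^2}^2\dd t'\le\|f(s)\|_{L^2}^2
\end{equation}
for $s=0$ and almost every $s>0$, and all $t>s$.

A weak solution is a \emph{limit solution} if $f$ is the weak-$*$ limit in $L^\infty_tL^2$ of a sequence $f^k$ with $|\hat f^k(0)|\le|\hat f_0|$, where each $f^k$ either comes from a Leray--Hopf solution for a symbol $m_k\ge m$ or solves the Friedrichs system \eqref{Fr}. Leray--Hopf solutions and limit solutions are both called \emph{admissible}.
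\end{definition}

The vanishing viscosity limits of \cite{MX} are limit solutions, with $m_k(r)=m(r)+\epsilon_kr^2$. We keep both classes because we do not claim that limit solutions on the whole plane satisfy \eqref{EI} for $s>0$. Our main result is as follows.

\begin{theorem}\label{thm1}
Let $\alpha\in[0,1[$, $\beta\in]0,2[$, $\nu>0$, $m(r)=\nu r^\beta$ and $\theta_0\in\dot H^\kappa$. Then \eqref{gQG} has an admissible solution, and every admissible solution has the following properties.
\begin{enumerate}[(1)]
\item $\theta\in\mathcal C^\infty([T_2,\infty[\times\R^2)$, where
\begin{equation}\label{T2}
T_2=\frac{C(\alpha,\beta)}{\nu}\Big(\frac{\|\theta_0\|_{\dot H^\kappa}}\nu\Big)^{\frac{\beta}{D-\beta}}.
\end{equation}
Moreover $\|\Lambda^r\theta(t)\|_{\dot H^\kappa}\le C(\alpha,\beta,r)(\nu t)^{-r/\beta}\|\theta_0\|_{\dot H^\kappa}$ for all $r\ge0$ and $t\ge T_2$.
\item If $\Lambda^\kappa\theta_0\in H^\sigma$ with $\sigma>D-\beta$, then $\theta\in\mathcal C^\infty(]0,T_1]\times\R^2)$ for some $T_1>0$ depending only on $\alpha,\beta,\nu,\sigma$ and $\|\Lambda^\kappa\theta_0\|_{H^\sigma}$.
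\end{enumerate}
\end{theorem}

The dissipation does not have to be of positive order. What matters is the Osgood-type condition
\begin{equation}\label{Osg}
\int_1^\infty\frac{\mathrm dr}{r\,m(r)}<\infty .
\end{equation}

\begin{theorem}\label{thm2}
Let $\alpha\in[0,1[$ and $\theta_0\in\dot H^\kappa$, and assume \eqref{Osg}. Then \eqref{gQG} has an admissible solution. There are $c,C>0$ depending only on $\alpha$ such that, if $N>0$ satisfies $N^D\|\theta_0\|_{\dot H^\kappa}\le c\,m(N)$, then every admissible solution belongs to $\mathcal C^\infty([T,\infty[\times\R^2)$ with
\[
T=C\int_N^\infty\frac{\mathrm dr}{r\,m(r)}.
\]
\end{theorem}

Such an $N$ exists for every datum if $m(r)/r^D\to\infty$ as $r\to0$.

It is natural to ask whether \eqref{Osg} is needed, and whether Leray--Hopf solutions have to wait at all. To answer this we set
\[
\beta_*:=\frac23(2\alpha-1)-2\kappa=
\begin{cases}\frac23(2\alpha-1)&\text{if }\kappa=0,\\[2pt] \frac13(1+\alpha)&\text{if }\kappa=\frac{\alpha-1}2,\end{cases}
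\]
and consider symbols which are smooth for large $r$ and satisfy there
\begin{equation}\label{M}
r\,m'(r)\le\beta\, m(r)\ \text{ for some }\beta\in]0,\beta_*[,\qquad |m^{(l)}(r)|\le C_l\,m(r)\ \text{ for all }l\ge1 .
\end{equation}

\begin{theorem}\label{thm3}
Let $\alpha\in[0,1[$, with $\alpha>\frac12$ if $\kappa=0$, and assume \eqref{M}. There exist $\theta_0\in\dot H^\kappa$, $T\in]0,\infty]$ and a continuum of Leray--Hopf solutions $\theta\in\mathcal C([0,\infty[;\dot H^\kappa)$ with datum $\theta_0$, such that for every $t<T$ the distribution $\theta(t)$ is not $\mathcal C^1$ on any nonempty open set.

If \eqref{Osg} fails, then $T=\infty$. If \eqref{Osg} holds, then $T<\infty$ and $\theta(t)=0$ for $t\ge T$. When $\kappa=0$, the solutions are bounded in $\mathcal C^\sigma(\R^2)$ for some $\sigma>0$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\alpha\in[0,1[$, with $\alpha>\frac12$ if $\kappa=0$.
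\begin{enumerate}[(1)]
\item Suppose that $m$ satisfies \eqref{M} and $m(r)/r^D\to\infty$ as $r\to0$. Then all Leray--Hopf solutions are eventually smooth if and only if \eqref{Osg} holds.
\item If $m(r)=\nu r^\beta$ with $0<\beta<\beta_*$, then Theorem \ref{thm1}(1) becomes false, for every prescribed positive value of $\|\theta_0\|_{\dot H^\kappa}$, when $C(\alpha,\beta)$ in \eqref{T2} is replaced by a sufficiently small constant.
\end{enumerate}
\end{corollary}

The general criterion is proved in Section \ref{secGC}. It is applied to Theorems \ref{thm1} and \ref{thm2} in Section \ref{secER}. Section \ref{secCI} contains the proofs of Theorem \ref{thm3} and Corollary \ref{cor}. Admissible solutions are constructed in the appendix.

\begin{remark}
Theorem \ref{thm1} with $\kappa=0$ contains the main theorem of \cite{MX}, since $2+\alpha-\beta<2$ in the range considered there. Part (2) is included to make this comparison complete; local well-posedness at this regularity is known, see \cite{JKM}. Part (1) uses no maximum principle, so it also applies to the Navier--Stokes equations with dissipation of any positive order (Proposition \ref{propNS}).
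\end{remark}

\begin{remark}
The proof of eventual regularity follows a front which travels to infinite frequency in finite time. This is an energy counterpart of the shrinking scale in the moduli of continuity of \cite{Kis,MX}. The locality of the energy flux is a classical idea, see \cite{CCFS}, and recursions on tail energies were used near the critical exponent in \cite{BMR}. The summable sequence of waiting times resembles the one in the Lebeau--Robbiano argument \cite{LR}.
\end{remark}

\begin{remark}
Theorem \ref{thm3} is proved by convex integration, which was first applied to the case $\alpha=0$ by Buckmaster, Shkoller and Vicol \cite{BSV}. Our scheme is closest to the stationary one of Cheng, Kwon and Li \cite{CKL}, and our regularity threshold $\frac{2\alpha-1}3$ equals theirs when $\alpha=0$. The error is written in double divergence form as in \cite{IM}. The idea of obtaining the energy inequality from a rapidly decreasing energy profile comes from \cite{CDD,DR}. With an external force, non-uniqueness in both of our classes was proved for $\alpha=0$ and for less singular velocities in \cite{MS}. The solutions here are unforced. The additional ingredient is a schedule in which the frequency layers die one after another.
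\end{remark}

\begin{remark}
Take $m(r)=\log^a(e+r)$. For $\kappa=0$ and every $\alpha\in[0,1[$, all Leray--Hopf solutions are eventually smooth exactly when $a>1$. Sufficiency is Theorem \ref{thm2}. For $a\le1$, note that the nonlinearity vanishes on radial functions, so $\hat\theta=(1+|\xi|)^{-2}e^{-tm(|\xi|)}$ defines a Leray--Hopf solution. It is never smooth at the origin, because $\hat\theta\ge(e+|\xi|)^{-2-t}$. The obstruction in Theorem \ref{thm3} is instead nonlinear. For $m(r)=\log(e+r)\log\log(e^e+r)$ the linear flow smooths instantly, but \eqref{Osg} fails.
\end{remark}

\begin{remark}
We do not decide whether a smooth solution of the supercritical equation can blow up. The data in Theorem \ref{thm3} are rough, and we do not show that those solutions are vanishing viscosity limits. The optimality of \eqref{T2} for supercritical $\beta\ge\beta_*$ is also left open, as is the necessity of \eqref{Osg} when $\kappa=0$ and $\alpha\le\frac12$.
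\end{remark}

\section{Preliminaries}

This section fixes the notation, gives a meaning to the nonlinear term and records a Gronwall lemma.

\medskip\noindent
$\diamond$ $A\lesssim B$ means $A\le CB$, and $A\approx B$ means $A\lesssim B\lesssim A$.\\
$\diamond$ On $\R^n$ we put $\hat f(\xi)=(2\pi)^{-n}\int e^{-ix\cdot\xi}f\dd x$, so that $\widehat{fg}=\hat f*\hat g$. The spectrum of $f$ is the support of $\hat f$.\\
$\diamond$ For a symbol $a(\xi,\eta)$ we define $\widehat{T_a(f,g)}(\zeta)=\int a(\xi,\zeta-\xi)\hat f(\xi)\hat g(\zeta-\xi)\dd\xi$.\\
$\diamond$ $\xi\wedge\eta=\xi^\perp\cdot\eta$, and $B_r(\xi)$ is the ball of radius $r$ centered at $\xi$.

\medskip
Symmetrizing the symbol gives $u\cdot\nabla\theta=T_b(\theta,\theta)$, where
\[
b(\xi,\eta)=-\tfrac12(\xi\wedge\eta)\big(|\xi|^{\alpha-1}-|\eta|^{\alpha-1}\big).
\]
Hence $f=\Lambda^\kappa\theta$ solves
\begin{equation}\label{feq}
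\partial_tf+\cN(f,f)+m(\Lambda)f=0,\qquad\cN=T_\fn,\quad \fn(\xi,\eta)=\frac{|\xi+\eta|^\kappa}{|\xi|^\kappa|\eta|^\kappa}\,b(\xi,\eta).
\end{equation}
When $\xi_1+\xi_2+\xi_3=0$, we write $\fn_1=\fn(\xi_2,\xi_3)$, $\fn_2=\fn(\xi_3,\xi_1)$ and $\fn_3=\fn(\xi_1,\xi_2)$.

\begin{lemma}\label{lemsym}
Let $d=1+\alpha-\kappa=D-1$. Then
\begin{equation}\label{sym1}
\fn_1+\fn_2+\fn_3=0,\qquad|\fn_i|\lesssim|\xi_i|^d\quad(i=1,2,3),
\end{equation}
and
\begin{equation}\label{sym2}
|\fn_2|\lesssim|\xi_1|^{d-1}|\xi_3|\quad\text{if}\quad|\xi_1|\le|\xi_2|\le|\xi_3|.
\end{equation}
\end{lemma}

\begin{proof}
Put $p_i=|\xi_i|^{\alpha-1}$. We have $\xi_1\wedge\xi_2=\xi_2\wedge\xi_3=\xi_3\wedge\xi_1$. So $\fn_1$ is the product of $|\xi_1|^{2\kappa}(p_2-p_3)$ and a factor invariant under cyclic permutations. Since $|\xi_i|^{2\kappa}$ equals $1$ or $p_i$, the cyclic sum vanishes.

Let $|\xi|\le|\eta|$ and $\zeta=\xi+\eta$. We claim that
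\[
|b(\xi,\eta)|\le|\xi|^\alpha|\eta|,\qquad|b(\xi,\eta)|\lesssim|\zeta|^2|\eta|^{\alpha-1}.
\]
The first bound is immediate. It implies the second if $|\xi|\le|\eta|/2$, because then $|\zeta|\approx|\eta|$. If $|\xi|>|\eta|/2$, we use $|\xi\wedge\eta|\le|\zeta||\eta|$ and $\big||\xi|^{\alpha-1}-|\eta|^{\alpha-1}\big|\lesssim|\zeta||\eta|^{\alpha-2}$.

Now $\kappa\le0$, $\alpha-1-2\kappa\le0$ and $|\eta|\ge|\zeta|/2$. The second bound therefore gives $|\fn(\xi,\eta)|\lesssim|\zeta|^{2+\kappa}|\eta|^{\alpha-1-2\kappa}\lesssim|\zeta|^d$. The first bound gives \eqref{sym2}, since $|\xi_3|\le2|\xi_2|$ in that case.
\end{proof}

In particular
\begin{equation}\label{Nbd}
|\widehat{\cN(f,g)}(\zeta)|\lesssim|\zeta|^d\,(|\hat f|*|\hat g|)(\zeta)\lesssim|\zeta|^d\|f\|_{L^2}\|g\|_{L^2}.
\end{equation}
Thus $\cN$ is continuous from $L^2\times L^2$ to $H^{-l}$ for large $l$, and \eqref{feq} is understood in that space. This is the commutator formulation of \cite{Res,Mar,CCCGW}, written in Fourier variables.

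\begin{lemma}\label{lemGr}
Let $a>0$, $g\ge0$, and let $y$ be measurable with $0\le y\le Y$ on an interval with left endpoint $t_0$. Suppose that
\[
y(t)+a\int_s^ty\dd t'\le y(s)+g(t-s)
\]
for almost every $s$ and all $t>s$. Then $y(t)\le Ye^{-a(t-t_0)}+g/a$ for all $t$. If the hypothesis also holds for $s=t_0$, then $Y$ may be replaced by $y(t_0)$.
\end{lemma}

\begin{proof}
The function $y+\int_{t_0}^t(ay-g)$ agrees almost everywhere with a nonincreasing function. Hence $y'\le g-ay$ in the sense of distributions, and $e^{at}(y-g/a)$ also agrees almost everywhere with a nonincreasing function. The essential limit of $y$ at $t_0$ is at most $Y$, and it is at most $y(t_0)$ under the additional hypothesis. This proves the bound for almost every $t$. Letting $s\uparrow t$ in the hypothesis extends it to every $t$.
\end{proof}

\section{The Tail Energies and the General Criterion}\label{secGC}

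In this section the dimension $n$ and the exponent $D>0$ are arbitrary. Let $W(r)=\min\{1,(r-1)_+\}$. Given $N_0>0$ and a function $f(t)\in L^2(\R^n)$, put
\[
N_j=4^jN_0,\qquad m_j=m(N_j),\qquad E_j(t)=\int W(|\xi|/N_j)\,|\hat f(t,\xi)|^2\dd\xi .
\]
Then $E_j\le E_{j-1}$, and
\begin{equation}\label{sand}
\int_{|\xi|\ge2N_j}|\hat f|^2\dd\xi\le E_j\le\int_{|\xi|\ge N_j}|\hat f|^2\dd\xi .
\end{equation}

\begin{definition}
We say that $f$ \emph{obeys the tail inequalities} with constants $\cE,C_*$ if $\|\hat f(t)\|_{L^2}\le\cE$ for all $t\ge0$ and, for every $N_0>0$ and $j\ge1$,
\begin{equation}\label{tail}
E_j(t)+2m_j\int_s^tE_j\dd t'\le E_j(s)+C_*\int_s^t\Big(N_0^D\cE+\sum_{i=0}^{j-1}N_i^DE_i^{1/2}\Big)E_{j-1}\dd t'
\end{equation}
for $s=0$ and almost every $s>0$, and all $t>s$.
\end{definition}

The source term for $E_j$ in \eqref{tail} involves only tails of lower index. This allows an induction on $j$.

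\begin{proposition}\label{propGC}
Suppose that $f$ obeys the tail inequalities, and let $\rho=4^{-2D-2}$.
\begin{enumerate}[(1)]
\item Assume \eqref{Osg} and $3C_*N_0^D\cE\le\rho\,m(N_0)$. Then
\[
\|\Lambda^rf(t)\|_{L^2}\le C_rN_0^r\cE\quad\text{for all }r\ge0\text{ and }t\ge C(D)\int_{N_0}^\infty\frac{\mathrm dr'}{r'm(r')}.
\]
The constant $C_r$ depends only on $r,n,D$ and the ratios $m_j/m_0$.
\item Assume $m(r)=\nu r^\beta$ with $\beta<D$, and $\cE+\|\langle\xi\rangle^\sigma\hat f(0)\|_{L^2}\le K$ with $\sigma>D-\beta$. Then there is $T_1>0$ such that $f$ is bounded in $H^r$ on $[t,T_1]$ for all $r$ and all $t\in]0,T_1]$. Apart from $r$ and $t$, these bounds and $T_1$ depend only on $K,\sigma,\nu,\beta,n,D,C_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put $S_j=\sum_{i\ge j}1/m_i$. Since $m$ is nondecreasing,
\[
S_1\le\frac1{\log4}\int_{N_0}^\infty\frac{\mathrm dr}{r\,m(r)}<\infty,
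\]
and in particular $m_j\to\infty$. Define
\[
K_j=\frac12\log\Big(\frac2\rho\Big)\Big(\frac{S_1}{S_j}\Big)^{1/2},\qquad t_j=\sum_{i=1}^j\frac{K_i}{m_i},\qquad\rho_j=e^{-2K_j}+\frac{\rho\,m_0}{2m_j}.
\]
Then $\rho_j\le\rho$ and $\rho_j\to0$. From $(S_j-S_{j+1})S_j^{-1/2}\le2(S_j^{1/2}-S_{j+1}^{1/2})$ we get $t_j\le S_1\log(2/\rho)$ for all $j$. We claim that
\begin{equation}\label{ind}
E_j(t)\le\cE^2\rho_1\cdots\rho_j\quad\text{for }t\ge t_j .
\end{equation}
This is clear for $j=0$, with $t_0=0$. Assume it for all indices less than $j$, and put $Y=\cE^2\rho_1\cdots\rho_{j-1}$. For $t\ge t_{j-1}$ and $i<j$ we have $N_i^DE_i^{1/2}\le4^{-i}N_0^D\cE$. So the bracket in \eqref{tail} is at most $3N_0^D\cE$, and $E_j\le E_{j-1}\le Y$. Lemma \ref{lemGr} with $a=2m_j$ and $g=\rho m_0Y$ gives
\[
E_j(t)\le Y\Big(e^{-2m_j(t-t_{j-1})}+\frac{\rho\,m_0}{2m_j}\Big)\le Y\rho_j\quad\text{for }t\ge t_j,
\]
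which is \eqref{ind}. For $t\ge\sup_jt_j$, \eqref{sand} now yields
\[
\int|\xi|^{2r}|\hat f(t)|^2\dd\xi\le(2N_0)^{2r}\cE^2+\cE^2\sum_{j\ge0}(8N_j)^{2r}\rho_1\cdots\rho_j .
\]
The series converges for every $r$ because $\rho_j\to0$.

(2) We may assume $\sigma<D$. Take $N_0=1$, so that $E_j(0)\le K^24^{-2\sigma j}$. We first show that, for a suitable $T_1$,
\begin{equation}\label{loc}
E_j(t)\le2K^24^{-2\sigma j}\quad\text{for all }j\ge0\text{ and }t\in[0,T_1].
\end{equation}
If this holds for all indices less than $j$, then $C_*$ times the bracket in \eqref{tail} is at most $2m_j\eta_j$, where
\[
\eta_j=CK\nu^{-1}4^{-(\sigma+\beta-D)j}.
\]
Choose $J$ such that $2\cdot4^{2\sigma}\eta_j\le1$ for $j>J$. For $1\le j\le J$, \eqref{tail} gives $E_j(t)\le E_j(0)+C_JK^3t$, while $E_0\le K^2$. Hence \eqref{loc} holds for $j\le J$ if $T_1$ is small. For $j>J$ it follows by induction from Lemma \ref{lemGr}, which gives $E_j(t)\le E_j(0)+\eta_j\sup_{[0,T_1]}E_{j-1}$.

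Given $t\in]0,T_1]$, choose $J'$ with $\sum_{j>J'}j/m_j\le t$, and put $t_j=\sum_{J'<i\le j}i/m_i$. By Lemma \ref{lemGr},
\[
\sup_{[t_j,T_1]}E_j\le(e^{-2j}+\eta_j)\sup_{[t_{j-1},T_1]}E_{j-1},\qquad j>J'.
\]
The factor tends to $0$, and we conclude as in (1).
\end{proof}

\section{Eventual regularity for $\alpha\in[0,1[$ and $\beta\in]0,2[$}\label{secER}

\subsection{The flux through a given frequency}

\begin{lemma}\label{lemflux}
Let $\theta$ be a Leray--Hopf solution for a symbol $\tilde m\ge m$ and let $f=\Lambda^\kappa\theta$, or let $f$ solve \eqref{Fr}. Then $f$ obeys the tail inequalities for $m$, with any $\cE\ge\|\hat f(0)\|_{L^2}$ and with $C_*=C_*(\alpha)$.
\end{lemma}

\begin{proof}
Write $N=N_j$ and $V(\xi)=1-W(|\xi|/N)$. The function $V$ has compact support. By \eqref{feq} and \eqref{Nbd}, the restriction of $\hat f$ to any ball is Lipschitz in time with values in $L^2$. Therefore
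\begin{equation}\label{low}
\frac{\mathrm d}{\mathrm dt}\int V|\hat f|^2+2\int V\tilde m|\hat f|^2=-2\,\mathrm{Re}\int_{\xi_1+\xi_2+\xi_3=0}V(\xi_1)\,\fn_1\,\hat f(\xi_1)\hat f(\xi_2)\hat f(\xi_3),
\end{equation}
and the last integral converges absolutely. The same identity holds for \eqref{Fr}, with $\tilde m=m$, since there $f=J_kf$.

Put $W_i=W(|\xi_i|/N)$. By symmetrization and \eqref{sym1}, the symbol $V(\xi_1)\fn_1$ may be replaced by $-S/3$, where
\[
S=\sum_{i=1}^3W_i\fn_i=(W_1-W_3)\fn_1+(W_2-W_3)\fn_2 .
\]
As $S$ is symmetric, it suffices to consider $|\xi_1|\le|\xi_2|\le|\xi_3|$. Then $S=0$ unless $|\xi_1|\le2N$ and $|\xi_3|\ge N$, in which case $|\xi_2|\ge N/2$. Moreover $|W_2-W_3|\le|\xi_1|/N$, and this difference vanishes unless $|\xi_2|\le2N$, in which case $|\xi_3|\le4N$. Lemma \ref{lemsym} thus gives $|S|\lesssim|\xi_1|^d$.

By the Cauchy--Schwarz inequality and \eqref{sand}, the right side of \eqref{low} is bounded in absolute value by
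\[
C\int_{|\xi|\le2N_j}|\xi|^d|\hat f|\dd\xi\ \int_{|\xi|\ge N_j/2}|\hat f|^2\dd\xi\lesssim\Big(N_0^D\cE+\sum_{i=0}^{j-1}N_i^DE_i^{1/2}\Big)E_{j-1}.
\]
Here we split the ball $|\xi|\le2N_j$ at the radii $2N_i$ and used $D=d+n/2$ with $n=2$. Now integrate \eqref{low} over $[s,t]$ and subtract it from \eqref{EI}, written in Fourier variables. Since $\tilde m(|\xi|)\ge m_j$ on the support of $1-V$, we obtain \eqref{tail}.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}

Existence is Proposition \ref{propEx}. Let $\cE=\|\hat f_0\|_{L^2}$, which we may assume positive. By Lemma \ref{lemflux}, Proposition \ref{propGC} applies to every Leray--Hopf solution. It also applies, with bounds independent of $k$, to the approximations $f^k$ of a limit solution. These bounds pass to the weak-$*$ limit for almost every time, and then for every time by weak continuity.

Suppose that $f$ is bounded in every $H^r$ on a closed time interval. By \eqref{Nbd}, $\cN$ maps $H^{r+d}\times H^{r+d}$ continuously to $H^r$ for $r>1$. Differentiating \eqref{feq} repeatedly, we see that all time derivatives of $f$ are bounded in every $H^r$. Since $-\kappa\ge0$, the function $\theta=\Lambda^{-\kappa}f$ is smooth on that interval. Hence Theorem \ref{thm2} and Theorem \ref{thm1}(2) follow from the two parts of Proposition \ref{propGC}.

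Finally, let $m(r)=\nu r^\beta$. The waiting time in Proposition \ref{propGC}(1) is $C(D)/(\beta\nu N_0^\beta)$. Given $t$, choose $N_0$ so that this time equals $t$. Since $\beta<2\le D$, the smallness condition $3C_*N_0^{D-\beta}\cE\le\rho\nu$ is equivalent to $t\ge T_2$, with $T_2$ of the form \eqref{T2}. The ratios $m_j/m_0=4^{\beta j}$ do not depend on $N_0$. This proves Theorem \ref{thm1}(1).\qed

\subsection{The fractional Navier--Stokes equations}

Consider
\begin{equation}\label{NS}
\partial_tv+v\cdot\nabla v+\nabla p+\nu\Lambda^\beta v=0,\quad\mathrm{div}\,v=0,\quad x\in\R^3 .
\end{equation}
Eventual regularity goes back to Leray for $\beta=2$ and was proved in \cite{JW} for $\beta\ge\frac53$. It is pointed out in \cite{CH} that the maximum principle argument for the quasi-geostrophic equation does not seem to apply here. The general criterion does apply.

\begin{proposition}\label{propNS}
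Let $\beta\in]0,\frac52[$. Every weakly continuous $L^2$ solution of \eqref{NS} which satisfies \eqref{EI}, with $f=v$ and $m(r)=\nu r^\beta$, is smooth for
\[
t\ge C(\beta)\nu^{-1}\big(\|v(0)\|_{L^2}/\nu\big)^{\frac{2\beta}{5-2\beta}}.
\]
\end{proposition}

\begin{proof}
Write $v_l=\hat v(\xi_l)$. In \eqref{low}, the product $\fn_1\hat f(\xi_1)\hat f(\xi_2)\hat f(\xi_3)$ is replaced by
\[
Z_1=\tfrac i2\big[(v_2\cdot\xi_3)(v_3\cdot v_1)+(v_3\cdot\xi_2)(v_2\cdot v_1)\big],
\]
and $Z_2,Z_3$ are defined cyclically. Since $v_l\cdot\xi_l=0$, we have $Z_1+Z_2+Z_3=0$ and $|Z_l|\le|\xi_l||v_1||v_2||v_3|$. These are \eqref{sym1} and \eqref{sym2} with $d=1$, and \eqref{Nbd} also holds with $d=1$. The proofs of Lemma \ref{lemflux} and Theorem \ref{thm1}(1) then apply with $n=3$ and $D=\frac52$.
\end{proof}

\section{Singular Leray--Hopf solutions for $\beta\in]0,\beta_*[$}\label{secCI}

\subsection{Parameters and norms}

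Assume \eqref{M}. Choose $\sigma$ with
\[
\kappa+\frac\beta2<\sigma<\frac{2\alpha-1}3,\qquad\text{and put}\quad h=1-\alpha+2\sigma .
\]
Then $\beta<\frac23$, $\sigma<\min\{\alpha,\frac13\}$, $h>0$ and $2h<1+\sigma$. In particular $h<1$. We can therefore fix $\varepsilon\in]0,\frac14[$ so small that, with $\gamma=\varepsilon^2$,
\begin{equation}\label{eps}
(h+\gamma)(1+\varepsilon)^2<h+\varepsilon\min\{1+\sigma,1+h\},\qquad\varpi:=\varepsilon(2\sigma-2\kappa-2\gamma-\beta)>0 .
\end{equation}
Fix also an integer $M\ge\varepsilon^{-3}$. For a large number $\lambda_0$, set
\[
\lambda_{q+1}=\lambda_q^{1+\varepsilon},\qquad\delta_q=\lambda_q^{-h},\qquad L_q=\lambda_q^\gamma,\qquad\Gamma_q=m(2\lambda_q).
\]
In this section implicit constants never depend on $q$ or $\lambda_0$, and $\lambda_0$ is increased finitely many times. For each $c>0$ we have $\sup_q2^q\lambda_q^{-c}\to0$ as $\lambda_0\to\infty$.

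Let $\phi$ be a real Schwartz function with spectrum in $B_1(0)$ and $\phi(x)=1+O(|x|^M)$ at the origin. To obtain one, take a real Schwartz function $\phi_0$ with spectrum in $B_1(0)$ and $\phi_0(0)=1$, and multiply it by a Taylor polynomial of $1/\phi_0$.

Let $z$ be a nonincreasing function with $z=1$ on $]-\infty,0]$, $z=0$ on $[1,\infty[$ and $|z^{(l)}|\le C^{l+1}(l!)^2$. Define
\[
t_1=0,\qquad t_{q+1}=t_q+\frac{\varpi\log\lambda_q}{16\,\Gamma_q},\qquad t_q^+=t_q+\frac1{\Gamma_q}\le t_{q+1},
\]
and
\begin{equation}\label{chi}
\chi_q(t)=\frac{z\big(\Gamma_{q+1}(t-t_{q+1})\big)}{1+e^{4\Gamma_q(t-t_q)}},\qquad q\ge1 .
\end{equation}
This is the time profile of the $q$-th layer. It is nonincreasing, at least $\frac12$ up to time $t_q$, and zero from time $t_{q+1}^+$ on. Since $y\mapsto(1+e^y)^{-1}$ is bounded and holomorphic in a strip, $|\chi_q^{(l)}|\le C(C\Gamma_{q+1})^l(l!)^2$.

For $L\ge1$ and $\tau>0$ we use the norms
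\[
|f|_L=\sum_{|\iota|\le M}L^{-|\iota|}\|\partial^\iota\hat f\|_{L^1},\qquad
\|f\|_{L,\tau}=\sum_{l\ge0}\frac{\tau^l}{(l!)^2}\sup_{t\ge0}|\partial_t^lf(t)|_L .
\]
Put $\tau_q=c_02^{-q}/\Gamma_{q+1}$, with a constant $c_0$ so small that $\sum_l(2\tau_q)^l(l!)^{-2}\sup|\chi_q^{(l)}|\lesssim1$. We abbreviate $\|\cdot\|_q=\|\cdot\|_{L_q,\tau_q}$. Since $2\tau_q\le\tau_{q-1}$, we have $\|\cdot\|_q\le\|\cdot\|_{L_q,2\tau_q}\le\|\cdot\|_{q-1}$.

The next two lemmas are proved in the last subsection.

\begin{lemma}\label{lemnorm}
Let $1\le L\le L'$ and $\tau>0$.
\begin{enumerate}[(a)]
\item If $a(\xi,\eta)$ and its derivatives of order at most $M$ are bounded by $A$ on the product of the spectra of $f$ and $g$, then $\|T_a(f,g)\|_{L,\tau}\lesssim A\|f\|_{L,\tau}\|g\|_{L,\tau}$. The analogous bound holds for linear multipliers. Multiplication by $e^{ik\cdot x}$ preserves the norm.
\item $\|\partial_tf\|_{L,\tau}\le2\tau^{-1}\|f\|_{L,2\tau}$.
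\item $\|f(t)\|_{L^\infty}\le\|f\|_{L,\tau}$ and $\|f(t)\|_{L^2}+\tau\|\partial_tf(t)\|_{L^2}\lesssim L\|f\|_{L,\tau}$.
\item $|\phi(\cdot/L)|_L=|\phi|_1$ and $\|(1-\phi(\cdot/L'))f\|_{L',\tau}\lesssim(L/L')^M\|f\|_{L,\tau}$.
\end{enumerate}
\end{lemma}

Let $\cD_1=\partial_1\partial_2$ and $\cD_2=\frac12(\partial_2^2-\partial_1^2)$, with symbols $d_1,d_2$. For $\xi=|\xi|(\cos\omega,\sin\omega)$, let $g_1(\xi)=|\xi|^{\alpha-1}\cos2\omega$ and $g_2(\xi)=|\xi|^{\alpha-1}\sin2\omega$.

\begin{lemma}\label{lemres}
If the segment from $\xi$ to $-\eta$ avoids the origin, then
\[
b(\xi,\eta)=\sum_{j=1}^2d_j(\xi+\eta)\,b_j(\xi,\eta),\qquad b_j(\xi,\eta)=-\frac{1-\alpha}2\int_0^1g_j\big((1-r)\xi-r\eta\big)\dd r .
\]
\end{lemma}

\subsection{The iteration}

We shall construct real functions $\theta_q$ ($q\ge1$) and $R_q=(R_{q,1},R_{q,2})$, starting from $R_0=0$, such that $\Theta_q=\theta_1+\dots+\theta_q$ solves
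\begin{equation}\label{relax}
\partial_t\Theta_q+T_b(\Theta_q,\Theta_q)+m(\Lambda)\Theta_q=\cD_1R_{q,1}+\cD_2R_{q,2}.
\end{equation}

The layer $\theta_q$ is given in terms of $R_{q-1}$ by an explicit formula. Let
\[
k_1^+=(1,0),\quad k_1^-=(0,1),\quad k_2^+=\tfrac1{\sqrt2}(1,1),\quad k_2^-=\tfrac1{\sqrt2}(1,-1).
\]
Then $g_j(k_j^\pm)=\pm1$, and $g_j$ vanishes at the other two vectors. Put
\begin{equation}\label{amp}
a_q=\delta_q^{1/2}\chi_q(t)\,\phi(x/L_q),\qquad w_{q,j}=\frac{R_{q-1,j}}{(1-\alpha)\,\delta_q^{1/2}\chi_q(t)},
\end{equation}
where $w_{q,j}$ is taken to be zero for $t\ge t_q^+$, and
\begin{equation}\label{layer}
\theta_q=\lambda_q^\kappa\Lambda^{-\kappa}\vartheta_q,\qquad
\vartheta_q=\lambda_q^{\frac{1-\alpha}2}\sum_{j=1}^2\sum_\pm(a_q\pm w_{q,j})\cos(\lambda_qk_j^\pm\cdot x).
\end{equation}

\begin{proposition}\label{propit}
If $\lambda_0$ is large, then for every $q\ge1$ there is $R_q$ such that \eqref{relax} holds and:
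\begin{enumerate}[(i)]
\item $\theta_q$ has spectrum in $\{\lambda_q/2\le|\xi|\le2\lambda_q\}$, and $R_q$ has spectrum in $\{|\xi|\le4\lambda_q\}$;
\item $\theta_q$ and $R_q$ vanish for $t\ge t_{q+1}^+$;
\item $\|w_{q,j}\|_{q-1}\lesssim\delta_q^{1/2}\lambda_q^{-\gamma}$ and $\|\theta_q\|_{L_q,2\tau_q}\lesssim\lambda_q^{-\sigma}$;
\item $\|R_{q,j}\|_q\le\delta_{q+1}\lambda_{q+1}^{-\gamma}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by induction, noting that $R_0=0$ has the required properties. Write $\lambda=\lambda_q$ and $\mu=\lambda_{q-1}$.

The function $R_{q-1}$ vanishes for $t\ge t_q^+$. For $t\le t_q^+$ we have $1/\chi_q=1+e^{4\Gamma_q(t-t_q)}$, whose $l$-th derivative is at most $C(4\Gamma_q)^l$. Since $\tau_{q-1}\Gamma_q\lesssim1$, Leibniz's rule and the inductive bound (iv) give the estimate for $w_{q,j}$ in (iii).

Let $k$ range over the eight vectors $k_j^\pm$ and $-k_j^\pm$. We can write
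\[
\vartheta_q=\sum_k\vartheta^k,\qquad\vartheta^k=\tfrac12\lambda^{\frac{1-\alpha}2}A_ke^{i\lambda k\cdot x},\qquad A_{k_j^\pm}=A_{-k_j^\pm}=a_q\pm w_{q,j}.
\]
Put $\theta^k=\lambda^\kappa\Lambda^{-\kappa}\vartheta^k$. The spectra of $\vartheta^k$ and $\theta^k$ lie in the disjoint balls $B_{4\mu}(\lambda k)$. By Lemma \ref{lemnorm}, both functions have $\|\cdot\|_{L_q,2\tau_q}$ norm $O(\lambda^{(1-\alpha)/2}\delta_q^{1/2})=O(\lambda^{-\sigma})$. This proves all the assertions on $\theta_q$.

It remains to write
\begin{equation}\label{err}
(\partial_t+m(\Lambda))\theta_q+2T_b(\Theta_{q-1},\theta_q)+\sum_{k+k'\ne0}T_b(\theta^k,\theta^{k'})+\Big[\sum_kT_b(\theta^k,\theta^{-k})+\sum_j\cD_jR_{q-1,j}\Big]
\end{equation}
in the form $\sum_j\cD_jR_{q,j}$. The first three terms have spectrum in $\{|\xi|\approx\lambda\}$. Since $\cD_1^2+\cD_2^2=\frac14\Delta^2$, we define their contributions to $R_{q,j}$ by applying $4\cD_j\Delta^{-2}$. This gains a factor $\lambda^{-2}$. Below, each bound for a symbol also holds for its derivatives of order at most $M$, and all contributions are measured in $\|\cdot\|_q$.

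\smallskip
\emph{Step 1: the linear term.} By \eqref{M}, the symbol $m(|\xi|)$ is $O(\Gamma_q)$ on the spectrum of $\theta_q$. Also $\tau_q^{-1}+\Gamma_q\lesssim2^q\lambda^{\beta(1+\varepsilon)}\lesssim\lambda$. By Lemma \ref{lemnorm}(a),(b), the contribution is $O(\lambda^{-1-\sigma})$.

\smallskip
\emph{Step 2: interaction with earlier layers.} For $i<q$, the symbol $b$ is $O(\lambda_i^\alpha\lambda)$ when $|\xi|\approx\lambda_i$ and $|\eta|\approx\lambda$. Since $\alpha>\sigma$, the contribution is at most
\[
C\lambda^{-1-\sigma}\sum_{i<q}\lambda_i^{\alpha-\sigma}\lesssim\lambda^{-1-\sigma}\mu^{\alpha-\sigma}.
\]
This bound also dominates that of Step 1.

\smallskip
\emph{Step 3: non-opposite directions.} On $B_{4\mu}(\lambda k)\times B_{4\mu}(\lambda k')$ we have $|\xi|^{\alpha-1}-|\eta|^{\alpha-1}=O(\mu\lambda^{\alpha-2})$, because $|k|=|k'|$. Thus $b=O(\mu\lambda^\alpha)$, and the contribution is $O(\mu\lambda^{\alpha-2-2\sigma})=O(\mu\lambda^{-1}\delta_q)$.

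\smallskip
\emph{Step 4: opposite directions.} By Lemma \ref{lemres}, the bracket in \eqref{err} equals
\[
\sum_j\cD_j\Big(R_{q-1,j}+\sum_kT_{\tilde b_j}(\vartheta^k,\vartheta^{-k})\Big),\qquad\tilde b_j=\frac{\lambda^{2\kappa}}{|\xi|^\kappa|\eta|^\kappa}\,b_j .
\]
On $B_{4\mu}(\lambda k)\times B_{4\mu}(-\lambda k)$,
\[
\tilde b_j=-\frac{1-\alpha}2\lambda^{\alpha-1}g_j(k)+O(\mu\lambda^{\alpha-2}).
\]
The remainder contributes $O(\mu\lambda^{-1}\delta_q)$. By \eqref{amp}, the constant part gives
\[
-\frac{1-\alpha}8\sum_kg_j(k)A_k^2=-\frac{1-\alpha}4\big[(a_q+w_{q,j})^2-(a_q-w_{q,j})^2\big]=-\phi(x/L_q)R_{q-1,j}.
\]
What is left is $(1-\phi(x/L_q))R_{q-1,j}$. By Lemma \ref{lemnorm}(d), its norm is at most $C\mu^{-\gamma\varepsilon M}\delta_q\le C\mu\lambda^{-1}\delta_q$.

\smallskip
This defines $R_q$. It is real, since the symbols are real and even and the set of directions is symmetric. It satisfies (i) and (ii), since each of its terms contains $R_{q-1}$ or a part of $\theta_q$ as a factor. Collecting the estimates, we find
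\[
\|R_{q,j}\|_q\lesssim\lambda^{-1-\sigma}\mu^{\alpha-\sigma}+\mu\lambda^{-1-h}=\mu^{-h-\varepsilon(1+\sigma)}+\mu^{-h-\varepsilon(1+h)}.
\]
On the other hand $\delta_{q+1}\lambda_{q+1}^{-\gamma}=\mu^{-(h+\gamma)(1+\varepsilon)^2}$. The inequality in \eqref{eps} is strict, so (iv) holds when $\lambda_0$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{thm3} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm3}]
\emph{Step 1: convergence.} The eight pieces of $\vartheta_q$ are orthogonal in $L^2$. Hence
\begin{equation}\label{en}
\|\theta_q(t)\|_{\dot H^\kappa}^2=H_q\chi_q(t)^2+G_q(t),
\end{equation}
where
\[
H_q=2\|\phi\|_{L^2}^2\lambda_q^{2(\kappa-\sigma+\gamma)},\qquad G_q=\lambda_q^{2\kappa+1-\alpha}\sum_j\|w_{q,j}\|_{L^2}^2 .
\]
By Proposition \ref{propit}(iii) and Lemma \ref{lemnorm}(c),
\begin{equation}\label{G}
G_q+\tau_{q-1}|G_q'|\lesssim\lambda_q^{-2\gamma}H_q .
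\end{equation}
Since $\kappa-\sigma+\gamma<0$, the series $\theta=\sum_q\theta_q$ converges in $\dot H^\kappa$, uniformly in time. Also $R_q\to0$ in $L^2$, uniformly in time. By \eqref{Nbd} we can pass to the limit in \eqref{relax}, so $\theta$ is a weak solution. If $\kappa=0$, then $\sigma>0$. In that case the bound $\|\theta_q\|_{L^\infty}\lesssim\lambda_q^{-\sigma}$ and Proposition \ref{propit}(i) show that $\theta$ is bounded in $\mathcal C^\sigma$.

\smallskip
\emph{Step 2: the energy inequality.} Put $Y_q=\Gamma_qH_q$. By \eqref{M} we have $\Gamma_{q+1}\le\lambda_q^{\beta\varepsilon}\Gamma_q$, and hence
\begin{equation}\label{Y}
Y_{q+1}\le\lambda_q^{-\varpi}Y_q .
\end{equation}
The function $G_q$ vanishes for $t\ge t_q^+$, and $\chi_q\ge(1+e^4)^{-1}$ for $t\le t_q^+$. So for large $\lambda_0$, \eqref{G} gives
\[
|G_q'|+2\Gamma_qG_q\le C2^q\lambda_q^{-2\gamma}Y_q\chi_q^2\le Y_q\chi_q^2 .
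\]
As $m\le\Gamma_q$ on the spectrum of $\theta_q$, it follows from \eqref{en} that
\[
P_q:=\frac{\mathrm d}{\mathrm dt}\|\theta_q\|_{\dot H^\kappa}^2+2\|m(\Lambda)^{1/2}\theta_q\|_{\dot H^\kappa}^2\le H_q(\chi_q^2)'+3Y_q\chi_q^2 .
\]
By \eqref{chi}, $(\chi_q^2)'\le0$ for all $t$, and $(\chi_q^2)'\le-4\Gamma_q\chi_q^2$ for $t\ge t_q$. Therefore
\[
P_q\le3Y_q\ \text{ for all }t,\qquad P_q\le-Y_q\chi_q^2\ \text{ for }t\ge t_q .
\]
Fix $Q$. If $t\ge t_Q$, then $P_1,\dots,P_Q$ are all nonpositive. Otherwise $t\in[t_q,t_{q+1}]$ for some $q<Q$. On this interval $\chi_q\ge\frac12\lambda_q^{-\varpi/4}$, by the choice of $t_{q+1}$. Using \eqref{Y}, we get
\[
\sum_{i\le Q}P_i\le-Y_q\chi_q^2+3\sum_{i>q}Y_i\le Y_q\Big(-\frac14\lambda_q^{-\varpi/2}+6\lambda_q^{-\varpi}\Big)\le0 .
\]
The layers have disjoint spectra, so $\Lambda^\kappa\Theta_Q$ satisfies \eqref{EI} for all $0\le s<t$. Letting $Q\to\infty$, we see that $\theta$ is a Leray--Hopf solution.

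\smallskip
\emph{Step 3: the lifetime.} Let $T=\lim t_q\in]0,\infty]$. Since $m$ is nondecreasing,
\[
\int_{2\lambda_q}^{2\lambda_{q+1}}\frac{\mathrm dr}{r\,m(r)}\le\frac{\varepsilon\log\lambda_q}{\Gamma_q}\le(1+\varepsilon)\int_{2\lambda_{q-1}}^{2\lambda_q}\frac{\mathrm dr}{r\,m(r)} .
\]
Thus $T<\infty$ exactly when \eqref{Osg} holds. In that case $\theta(t)=0$ for $t\ge T$, by Proposition \ref{propit}(ii).

\smallskip
\emph{Step 4: lack of regularity.} Fix $t<T$, so that $\chi_q(t)\ge\frac12$ for large $q$. Let $\varphi\in\mathcal C_c^\infty(\R^2)$ with $\int\varphi=1$, and put $I_q=\langle\theta(t),\varphi e^{-i\lambda_qx_1}\rangle$.

Apart from the piece of $\theta_q$ with $k=(1,0)$, every piece of every layer $\theta_i$ has its spectrum at distance at least $c\max\{\lambda_i,\lambda_q\}$ from $(\lambda_q,0)$. Since $\hat\varphi$ decays rapidly, these pieces contribute $O(\lambda_q^{-2})$ in total. By \eqref{layer} and Proposition \ref{propit}(iii), the remaining piece is
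\[
\tfrac12\lambda_q^{-\sigma}\big(\chi_q(t)\phi(x/L_q)+o(1)\big)e^{i\lambda_qx_1},
\]
uniformly in $x$ as $q\to\infty$. Hence $I_q=\frac12\lambda_q^{-\sigma}(\chi_q(t)+o(1))$. If $\theta(t)$ were $\mathcal C^1$ near the support of $\varphi$, we would have $I_q=O(\lambda_q^{-1})$. This is impossible because $\sigma<1$.

\smallskip
\emph{Step 5: non-uniqueness.} Let $z$ run through the convex combinations of two different cutoffs with the stated properties. The same $c_0$ and $\lambda_0$ work for all of them, and $T$ does not change. The construction is local in time, and no $\chi_q$ depends on $z$ for $t\le t_2$. So all the resulting solutions coincide on $[0,t_2]$. Their first layers are $\chi_1(t)$ times a fixed nonzero function, and these are distinct. Since the layers have disjoint spectra, the solutions are distinct.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) combines Theorems \ref{thm2} and \ref{thm3}. For (2), take a solution $\theta$ from Theorem \ref{thm3} with $m(r)=r^\beta$. By \eqref{scal}, the function $\nu\lambda^{\beta-\alpha-1}\theta(\nu\lambda^\beta t,\lambda x)$ is a Leray--Hopf solution with viscosity $\nu$. Its datum has norm $\nu\lambda^{\beta-D}\|\theta_0\|_{\dot H^\kappa}$, which takes every positive value as $\lambda$ varies. It is singular for all $t<T/(\nu\lambda^\beta)$, and this time is a fixed positive multiple of \eqref{T2}.
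\end{proof}

\subsection{Proof of the two technical lemmas}

\begin{proof}[Proof of Lemma \ref{lemnorm}]
(a) Derivatives of $\widehat{T_a(f,g)}(\zeta)$ fall on $a$ and on $\hat g$. Young's inequality and $L\ge1$ give $|T_a(f,g)|_L\lesssim A|f|_L|g|_L$. Time derivatives are handled by Leibniz's rule and the inequality $\binom li(l!)^{-2}\le(i!)^{-2}((l-i)!)^{-2}$. Linear multipliers are treated in the same way, and modulation only translates $\hat f$.

(b) This follows from $(l+1)^22^{-l-1}\le2$.

(c) We have $|f(x)|\le|f|_L$. Since $M\ge2$, we also have $|f(x)|\lesssim(1+|x|/L)^{-2}|f|_L$.

(d) The first identity is a change of variables. The Fourier transform of $(1-\phi(\cdot/L'))f$ is $\hat f-K*\hat f$, where $K=L'^2\hat\phi(L'\cdot)$. The kernel $K$ has integral $1$, and its moments of orders $1,\dots,M-1$ vanish. For $|\iota|<M$, Taylor's formula gives
\[
\|\partial^\iota(\hat f-K*\hat f)\|_{L^1}\lesssim L'^{|\iota|-M}\|\nabla^M\hat f\|_{L^1}\lesssim L'^{|\iota|}(L/L')^M|f|_L .
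\]
For $|\iota|=M$ the same bound follows from Young's inequality. We apply this to each time derivative of $f$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemres}]
Let $\zeta=\xi+\eta$ and $\xi_r=\xi-r\zeta=(1-r)\xi-r\eta$. Then $\xi\wedge\eta=\xi_r\wedge\zeta$ for every $r$, and
\[
|\xi|^{\alpha-1}-|\eta|^{\alpha-1}=(\alpha-1)\int_0^1(\xi_r\cdot\zeta)|\xi_r|^{\alpha-3}\dd r .
\]
Therefore $b=\frac{1-\alpha}2\int_0^1(\xi_r\wedge\zeta)(\xi_r\cdot\zeta)|\xi_r|^{\alpha-3}\dd r$. For $e=(\cos\omega,\sin\omega)$ and $\zeta=(\zeta_1,\zeta_2)$,
\[
(e\wedge\zeta)(e\cdot\zeta)=\zeta_1\zeta_2\cos2\omega+\tfrac12(\zeta_2^2-\zeta_1^2)\sin2\omega=-d_1(\zeta)\cos2\omega-d_2(\zeta)\sin2\omega .
\]
Taking $e=\xi_r/|\xi_r|$ gives the stated formula.
\end{proof}

\section{Appendix}

\subsection{Global existence of admissible solutions}

The following compactness argument is standard (cf. \cite{Res,Mar,CCCGW,LX}). We include it to cover our range of symbols.

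\begin{proposition}\label{propEx}
Let $\alpha\in[0,1[$, and suppose that $m(r)\to\infty$ as $r\to\infty$. For every $\theta_0\in\dot H^\kappa$ there exists a limit solution of \eqref{gQG}.
\end{proposition}

\begin{proof}
Let $J_k$ be the Fourier projection onto $\{|\xi|\le k\}$, and consider
\begin{equation}\label{Fr}
\partial_tf^k+J_k\cN(f^k,f^k)+m(\Lambda)f^k=0,\qquad f^k(0)=J_kf_0 .
\end{equation}
By \eqref{Nbd}, this is a locally Lipschitz differential equation in $J_kL^2$. By \eqref{sym1}, its solution satisfies \eqref{EI} with equality and is therefore global. The functions $f^k$ are bounded in $L^\infty_tL^2$, and $\partial_tf^k$ is bounded in $L^\infty_tH^{-l}$ for large $l$. By the Arzel\`a--Ascoli theorem, a subsequence converges weakly in $L^2$, at every time, to a weakly continuous function $f$ with $f(0)=f_0$.

Let $\hat\varphi\in\mathcal C_c^\infty$, so that $J_k\varphi=\varphi$ for large $k$. We have
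\[
\langle\cN(g,g),\varphi\rangle=(2\pi)^2\iint\hat\varphi(-\xi-\eta)\,\fn(\xi,\eta)\,\hat g(\xi)\hat g(\eta)\dd\xi\dd\eta .
\]
On $\{|\xi|\le K\}$ the kernel is bounded and compactly supported. This part is thus a Hilbert--Schmidt form, and it passes to the weak limit. For large $K$, the other part is at most $C_\varphi\int_{|\xi|\ge K/2}|\hat g|^2$. For $g=f^k$, the time integral of this quantity is at most $C_\varphi\|f_0\|_{L^2}^2/m(K/2)$, by \eqref{EI}. The same bound holds for $g=f$, by lower semicontinuity. Letting $k\to\infty$ and then $K\to\infty$ shows that $f$ solves \eqref{feq}.
\end{proof}

\end{document}
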